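\documentclass[11pt]{article}

\usepackage[a4paper, margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\bbox}{\vrule height7pt width4pt depth1pt}

\begin{document}
\title{On sets of directions in general position whose X-rays determine convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $U$ be a set of $d+1$ directions in general position in $\R^d$. We show that,
for all but countably many directions $v$, every convex body in $\R^d$ is determined
by its X-rays in the directions of $U \cup \{v\}$. Hence the least number of
directions in general position that determine convex bodies is exactly $d+2$.
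We also show that bodies with analytic boundary in $\R^3$ are distinguished from
each other by any seven directions in general position.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

A classical theorem of Gardner and McMullen \cite{GM80} says that four well chosen
X-ray pictures are enough to recognize any convex body in the plane. It answers a
question of Hammer \cite{H63}, who asked how many X-ray pictures of a convex body
are needed to reconstruct it.

A \emph{convex body} in $\R^d$, $d \geq 2$, is a compact convex set with non-empty
interior. Its \emph{X-ray} in a direction $u$ records, for every line parallel
to $u$, the length of the intersection of that line with the body. We represent
directions by non-zero vectors. A set $U$ of directions \emph{determines convex
bodies} if no two different convex bodies have equal X-rays in all the directions
of $U$. This property is preserved by invertible linear maps.

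In the plane the sets with this property are known precisely.

\begin{theorem}[\cite{GM80}]\label{theorem:GM}
A finite set of directions in the plane determines convex bodies if and only if it
is not contained in the set of edge directions of an affine image of a regular polygon.
\end{theorem}

It follows that three directions never suffice, while four directions with a
transcendental cross-ratio always do. Gardner and Gritzmann \cite{GG97} showed that
any seven directions with rational slopes suffice as well. For X-rays taken from
points rather than from directions, see Falconer \cite{F83} and Vol\v{c}i\v{c}
\cite{V86}.

In higher dimensions one can place four suitable directions in a common
two-dimensional subspace and apply Theorem \ref{theorem:GM} slice by slice. This
works only for very special sets of directions. The natural form of Hammer's problem
in $\R^d$ concerns directions in \emph{general position}, meaning that every $d$ or
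fewer of them are linearly independent. For such sets slicing gives nothing when
$d \geq 3$, since no slice contains three of the directions.

The basic obstruction comes from reflection groups. Let $W$ be a finite group
generated by orthogonal reflections of $\R^d$. The normals to the mirrors of the
reflections in $W$ are its \emph{root directions}. Let $\Delta$ be a product of
linear forms, one for each mirror, that vanish on these mirrors. Then
$\Delta \circ s=-\Delta$ for every reflection $s \in W$ (see \cite[Chapter 3]{Hum90}).
For small $\varepsilon>0$ the two sets
\begin{equation}\label{eq:example}
K_{\pm}=\{r\theta \,:\, \theta \in S^{d-1},\ 0 \leq r \leq 1 \pm \varepsilon\Delta(\theta)\}
\end{equation}
are different convex bodies. Every reflection of $W$ exchanges them and preserves
each line orthogonal to its mirror. Therefore $K_{+}$ and $K_{-}$ have equal X-rays
in all the root directions of $W$.

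For instance, let $W$ permute the coordinates of the hyperplane $\sum x_i=0$ in
$\R^{d+1}$. Its root directions include $e_1-e_2,\ldots,e_d-e_{d+1},e_{d+1}-e_1$, which
are in general position in this hyperplane. Any two sets of $d+1$ directions in
general position are linearly equivalent. Thus $d+1$ or fewer directions in general
position never determine convex bodies. In $\R^3$ there is also a known example with
six directions in general position, based on icosahedral symmetry
(see \cite[Chapter 2]{G06}). This leads to the following question.

\begin{question}\label{question:main}
Let $d \geq 3$. Is there a finite set of directions in general position in $\R^d$ that
determines convex bodies? If so, how small can it be?
\end{question}

We refer to Chapter 2 of Gardner's book \cite{G06} and to its list of open problems
for the background. It is asked there, in particular, whether \emph{every} seven
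directions in general position in $\R^3$ determine convex bodies. To the best of our
knowledge, no finite set of directions in general position was known to do so in any
dimension $d \geq 3$.

Our main result settles Question \ref{question:main}. We write $e_1,\ldots,e_d$ for
the standard basis of $\R^d$ and $e=e_1+\cdots+e_d$.

\begin{theorem}\label{theorem:main}
Let $d \geq 2$ and let $v \in \R^d$ have two coordinates whose ratio is a
transcendental number. Then the directions $e_1,\ldots,e_d,e,v$ determine convex bodies
in $\R^d$.
\end{theorem}

These $d+2$ directions are in general position whenever the coordinates of $v$ are
non-zero and distinct. For example, a convex body in $\R^3$ is determined by its
X-rays in the directions
\[
(1,0,0),\quad (0,1,0),\quad (0,0,1),\quad (1,1,1),\quad (1,2,\pi).
\]
Any $d+1$ directions in general position can be mapped linearly to $e_1,\ldots,e_d,e$,
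and only countably many directions are spanned by vectors with algebraic coordinates.
Together with the example \eqref{eq:example} this gives the following.

\begin{corollary}\label{corollary:main}
The least size of a set of directions in general position that determines convex
bodies in $\R^d$ is $d+2$. Moreover, every set of $d+1$ directions in general position
determines convex bodies once one more direction is added, with at most countably many
exceptions for the added direction.
\end{corollary}

Theorem \ref{theorem:main} gives no information on directions with algebraic
coordinates, and we do not settle the question about every seven directions for
arbitrary convex bodies. In Section \ref{sec:analytic} we settle it for bodies with
analytic boundary. For these we extend Theorem \ref{theorem:GM} to all dimensions by
showing that reflection groups are the only obstruction.

Our approach resembles that of Keller and Pinchasi \cite{KP19}. In the bipartite
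form of their theorem, each line through a blue point and a green point contains a red
point outside the segment between them. They first use convexity to show that each red
point matches the blue points with the green points in the way a reflection matches
the vertices of a polygon. They then use Chasles' theorem to turn these matchings into
an algebraic conclusion.

Our proof also has two steps, and the directions can be viewed as red points at infinity.
In the first step the blue and green points are the centroids of the pieces of the
symmetric difference of two bodies. Pairing these pieces and passing to their centroids
goes back to the planar argument of \cite{GM80}. In space the pieces have no cyclic
order, and we record their convex position by attaching an outer normal vector to each
of them. In the second step a linear identity between the centroids and the normals
takes the place of Chasles' theorem. We apply it to a derivation of the coordinates,
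a device in the spirit of Dehn's invariant \cite{D01}.

\section{Proof of Theorem \ref{theorem:main}}
\label{sec:proof}

For the first step let $U$ be any finite set of directions that contains two linearly
independent vectors. Suppose that $K \neq K'$ are convex bodies with equal X-rays in the
directions of $U$. We call the connected components of $\inter K \setminus K'$
\emph{blue pieces} and those of $\inter K' \setminus K$ \emph{green pieces}. The pieces
are pairwise disjoint open sets. The two bodies have the same volume, so neither contains
the other, and there are pieces of both colors.

Fix $u \in U$. The orthogonal projection of a convex body to $u^{\perp}$ is the closure
of the set where its X-ray is positive. Hence $K$ and $K'$ have the same projection. Let
$D$ be its interior in $u^{\perp}$. For $y \in D$ write
\[
\{t : y+tu \in K\}=[g(y),f(y)], \qquad \{t : y+tu \in K'\}=[g'(y),f'(y)].
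\]
The functions $f,f'$ are concave and $g,g'$ are convex, so all four are continuous on
$D$. Equality of the X-rays means that $f-g=f'-g'$. We may therefore define
\begin{equation}\label{eq:sigma}
m=\frac{f+g'}{2}=\frac{f'+g}{2}, \qquad \sigma_u(y+tu)=y+(2m(y)-t)u.
\end{equation}
The map $\sigma_u$ is an involution and a homeomorphism of the open cylinder $D+\R u$,
and it preserves volume by Fubini's theorem. The cylinder contains $\inter K$ and
$\inter K'$, and inside it $\sigma_u$ exchanges $K$ with $K'$. Consequently $\sigma_u$
maps every blue piece onto a green piece of the same volume, and vice versa.

The fixed points of $\sigma_u$ form the graph $t=m(y)$. No piece meets this graph,
because a point cannot be both blue and green. Being connected, each piece lies entirely
in the region $t>m(y)$ or entirely in the region $t<m(y)$. We call it \emph{$u$-upper}
or \emph{$u$-lower} accordingly. Thus $\sigma_u$ matches the $u$-upper pieces with the
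$u$-lower pieces.

Denote by $z(C)$ the centroid of a set $C$ of positive volume. Since $x-\sigma_u(x)$ is
always parallel to $u$, so is $z(K)-z(K')$. This holds for two independent directions,
and hence $z(K)=z(K')$. We take this point, which is interior to both bodies, as the
origin.

Let $\rho$ and $\rho'$ be the radial functions of $K$ and $K'$. They are continuous on
$S^{d-1}$. The blue pieces are exactly the sets
\begin{equation}\label{eq:radial}
C=\{r\theta \,:\, \theta \in \Theta,\ \rho'(\theta)<r<\rho(\theta)\},
\end{equation}
where $\Theta$ is a connected component of the open set $\{\rho>\rho'\}$. The \emph{base}
of such a piece is
\[
S(C)=\overline{C} \cap \inter K \cap \partial K'
    =\{\rho'(\theta)\theta \,:\, \theta \in \Theta\}.
\]
It is a non-empty relatively open subset of $\partial K'$. Define
\[
N(C)=\int_{S(C)} \nu,
\]
where $\nu$ is the outer unit normal of $K'$, defined almost everywhere, and the integral
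is taken with respect to surface area. For a green piece we define $S(C)$ and $N(C)$ in
the same way, with the roles of $K$ and $K'$ interchanged. Notice that neither $z(C)$ nor
$N(C)$ depends on a direction.

\begin{claim}\label{claim:matching}
For every $u \in U$ and every $u$-upper piece $C$ there are numbers $c_u(C)>0$ and
$a_u(C)>0$ such that
\begin{gather}
z(C)-z(\sigma_u C)=c_u(C)\,u, \label{eq:z}\\
\langle N(C),u\rangle=a_u(C), \qquad \langle N(\sigma_u C),u\rangle=-a_u(C). \label{eq:N}
\end{gather}
\end{claim}

\noindent {\bf Proof.}
As $\sigma_u$ preserves volume, $z(C)-z(\sigma_u C)$ is the average over $C$ of
$x-\sigma_u(x)=2(t-m(y))u$. The coefficient is positive on $C$, which proves \eqref{eq:z}.

For \eqref{eq:N}, consider first any blue piece $C$ and a point $x=y+tu$ of its base.
Since $x \in \inter K$, we have $y \in D$ and $g(y)<t<f(y)$. Since $x \in \partial K'$,
either $t=f'(y)$ or $t=g'(y)$. In the first case $t>(f'(y)+g(y))/2=m(y)$, so $C$ is
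$u$-upper because $x \in \overline{C}$. In the second case $t<(f(y)+g'(y))/2=m(y)$, so
$C$ is $u$-lower. The same reasoning applies to green pieces. Thus the base of a $u$-upper
piece lies on the graph of $f$ or of $f'$, and the base of a $u$-lower piece lies on the
graph of $g$ or of $g'$.

Now let $C$ be $u$-upper. The homeomorphism $\sigma_u$ exchanges the two bodies inside the
cylinder, so it maps $S(C)$ onto $S(\sigma_u C)$. Hence these two bases have the same
projection $D_C$ to $u^{\perp}$, and $D_C$ is open and non-empty. The integral of
$\langle \nu,u\rangle$ over the part of the upper boundary of a convex body that lies over
$D_C$ equals $|u|\vol_{d-1}(D_C)$. Over the corresponding part of the lower boundary it
equals $-|u|\vol_{d-1}(D_C)$. This gives \eqref{eq:N} with $a_u(C)=|u|\vol_{d-1}(D_C)$.
\bbox

\medskip

There may be infinitely many pieces, but we need only finitely many of them. Choose one
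piece, and let $\Omega$ be its orbit under the group of permutations of the pieces generated
by the $\sigma_u$, $u \in U$. The members of $\Omega$ are disjoint subsets of $K \cup K'$
with the same positive volume, so $\Omega$ is finite. Let $\Omega_u^{+}$ be the set of its
$u$-upper members. For every $u \in U$ the pairs $\{C,\sigma_u C\}$ with
$C \in \Omega_u^{+}$ form a perfect matching of $\Omega$. The first step is now complete.

\subsection{Forcing the directions to be algebraic}

From here on $U=\{e_1,\ldots,e_d,e,v\}$. We will show that the matchings just constructed
cannot exist. The following identity says that, whatever positions are assigned to the
pieces, a single linear map sends each direction to a weighted sum of the edge vectors of
its matching.

\begin{claim}\label{claim:closure}
For every function $w:\Omega \to \R^d$ there is a linear map $T:\R^d \to \R^d$ such that
\[
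Tu=\sum_{C \in \Omega_u^{+}} a_u(C)\bigl(w(C)-w(\sigma_u C)\bigr)
\qquad \text{for all } u \in U.
\]
\end{claim}

\noindent {\bf Proof.}
Define $T\xi=\sum_{C \in \Omega} \langle N(C),\xi\rangle\, w(C)$. For $\xi=u$, group the
terms into the pairs $\{C,\sigma_u C\}$ and apply \eqref{eq:N}.
\bbox

\medskip

After rescaling $v$ we may assume that $v_j=1$ and that $\tau=v_i$ is transcendental, for
some indices $i$ and $j$. Let $F \subset \R$ be the field generated by the coordinates of
$v$, the coordinates of the points $z(C)$, and the numbers $c_u(C)$, for the pieces of
$\Omega$.

There is a \emph{derivation} $\delta$ of $F$ with $\delta(\tau)=1$, that is, an additive map
$F \to F$ with $\delta(\alpha\beta)=\delta(\alpha)\beta+\alpha\delta(\beta)$. To obtain it,
extend $\tau$ to a transcendence basis of $F$ over $\mathbb{Q}$ and take the partial
derivative with respect to $\tau$. In characteristic zero a derivation extends to every
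finite algebraic extension (see \cite[Chapter VIII]{L02}). Note that $\delta$ vanishes on
$\mathbb{Q}$. We apply $\delta$ to vectors coordinate by coordinate.

Applying $\delta$ to \eqref{eq:z} gives
\[
\delta z(C)-\delta z(\sigma_u C)=\delta(c_u(C))\,u+c_u(C)\,\delta u
\qquad (u \in U,\ C \in \Omega_u^{+}).
\]
By Claim \ref{claim:closure} with $w=\delta z$, there is a linear map $T$ such that for every
$u \in U$
\begin{equation}\label{eq:key}
Tu=\mu_u u+\lambda_u\,\delta u, \qquad \text{where } \mu_u \in \R \text{ and }
\lambda_u=\sum_{C \in \Omega_u^{+}} a_u(C)\,c_u(C).
\end{equation}
By Claim \ref{claim:matching} all the terms of the last sum are positive, and so
$\lambda_u>0$.

The vectors $e_1,\ldots,e_d,e$ have rational coordinates, so $\delta$ annihilates them. By
\eqref{eq:key} they are all eigenvectors of $T$. Hence $T$ is diagonal and its diagonal
entries are equal, that is, $T$ is a scalar map. Now \eqref{eq:key} for $u=v$, together with
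$\lambda_v \neq 0$, shows that $\delta v$ is a multiple of $v$. The $j$-th coordinate of $v$
is $1$ and that of $\delta v$ is $0$, so $\delta v=0$. But the $i$-th coordinate of
$\delta v$ is $\delta(\tau)=1$. This contradiction proves Theorem \ref{theorem:main}.
\bbox

\section{An analytic version of Theorem \ref{theorem:main}}
\label{sec:analytic}

Call a convex body \emph{analytic} if its boundary is a real analytic hypersurface. Two
different analytic bodies cannot share an open part of their boundaries. This allows us to
identify the matchings $\sigma_u$ with the reflections of a finite group, as is done for
polygons in \cite{KP19}, and so to treat algebraic directions as well.

\begin{theorem}\label{theorem:analytic}
Let $U$ be a finite set of directions in $\R^d$, $d \geq 2$, some $d+1$ of which are in
general position. There exist two different analytic convex bodies with equal X-rays in the
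directions of $U$ if and only if an invertible linear map takes $U$ into the set of root
directions of a finite reflection group in $\R^d$.
\end{theorem}

\noindent {\bf Proof.}
The bodies in \eqref{eq:example} are analytic, so the condition is sufficient. For the
converse, let $K \neq K'$ be analytic bodies with equal X-rays in the directions of $U$. We
keep the notation of the first step of Section \ref{sec:proof}, except that $\Omega$ now
denotes the set of \emph{all} pieces. We first construct a connected graph on $\Omega$ on
which each $\sigma_u$ acts as a reflection. We then make this action linear.

The boundary of an analytic body contains no segment. Indeed, near an endpoint of a maximal
such segment, a defining function of the boundary would vanish along the line on one side and
not identically. Hence a line parallel to $u$ through a point of $\partial D$ meets each body
in a single point. By compactness $f,g,f',g'$ extend continuously to $\overline{D}$. Therefore
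\eqref{eq:sigma} defines a homeomorphism of the closed cylinder $\overline{D}+\R u$, which
contains $K \cup K'$.

By the implicit function theorem $\rho$ and $\rho'$ are analytic. Thus $Z=\{\rho=\rho'\}$ is
an analytic subset of $S^{d-1}$ with empty interior. By a theorem of \L ojasiewicz \cite{L64},
the sphere has a finite triangulation in which a given analytic subset is a subcomplex. Fix
such a triangulation for $Z$. By \eqref{eq:radial} the pieces correspond to the components of
$S^{d-1} \setminus Z$. Each open $(d-1)$-simplex lies in one component and each component
contains such a simplex. In particular $\Omega$ is finite.

Say that two different pieces are \emph{adjacent} if some point lies in the closures of both
and in the closure of no third piece.

\begin{claim}\label{claim:graph}
The adjacency graph on $\Omega$ is connected. For each $u \in U$ the map $\sigma_u$ is an
automorphism of this graph, every edge between a $u$-upper piece $C$ and a $u$-lower piece
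joins $C$ to $\sigma_u C$, and the subgraph induced on $\Omega_u^{+}$ is connected.
\end{claim}

\noindent {\bf Proof.}
Any two $(d-1)$-simplices of the triangulation are joined by a chain of such simplices in which
consecutive ones share a facet, and each facet belongs to exactly two of them. Suppose that two
consecutive simplices correspond to different pieces. Take $\theta$ in the relative interior of
their common facet. Then $\theta \in Z$, and the point $\rho(\theta)\theta$ lies in the closures
of these two pieces and of no other. Hence the graph is connected.

The map $\sigma_u$ is a homeomorphism of the closed cylinder that permutes the pieces, so it
preserves adjacency. Suppose that a $u$-upper piece $C$ and a $u$-lower piece $C'$ are adjacent,
and let $x=y+tu$ be a point that shows this. Then $t \geq m(y)$ and $t \leq m(y)$, so $x$ is fixed
by $\sigma_u$. Thus $x$ lies also in the closure of $\sigma_u C$. As $\sigma_u C \neq C$, we
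must have $\sigma_u C=C'$.

Finally, take a path between two $u$-upper pieces and replace each $u$-lower piece on it by its
image under $\sigma_u$. By what we have just shown, consecutive pieces remain adjacent or become
equal. This gives a walk inside $\Omega_u^{+}$.
\bbox

\medskip

For the second step we look for the reflection group in an eigenspace of the graph. This is a
familiar way of recovering a finite Coxeter group from its Cayley graph (see, e.g., \cite{IP13}).

Give $\R^{\Omega}$ the standard inner product and let $A$ be the adjacency matrix. Each
$\sigma_u$ acts on $\R^{\Omega}$ as an orthogonal involution that commutes with $A$. Call a
function $h \in \R^{\Omega}$ \emph{$u$-odd} if $h \circ \sigma_u=-h$. Such a function is
determined by its values on $\Omega_u^{+}$. By Claim \ref{claim:graph}, $A$ acts on these values
as the adjacency matrix of the connected graph induced on $\Omega_u^{+}$ minus a diagonal matrix
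with entries in $\{0,1\}$. After adding the identity we may apply the Perron--Frobenius theorem.
It shows that the largest eigenvalue $\kappa_u$ of $A$ on the $u$-odd functions is simple, and
that it has a $u$-odd eigenvector $\alpha_u$ that is positive on $\Omega_u^{+}$.

Let $\kappa=\max_{u \in U}\kappa_u$, let $V$ be the $\kappa$-eigenspace of $A$ in $\R^{\Omega}$,
and let $\Pi$ be the orthogonal projection onto $V$. Each $\sigma_u$ preserves $V$ and commutes
with $\Pi$. If $\kappa_u=\kappa$, then the $u$-odd functions in $V$ are the multiples of
$\alpha_u$. If $\kappa_u<\kappa$, then zero is the only $u$-odd function in $V$.

For $\xi \in \R^d$ let $N_{\xi} \in \R^{\Omega}$ be the function
$C \mapsto \langle N(C),\xi\rangle$. Define linear maps $M:\R^d \to V$ and $L:V \to \R^d$ by
\[
M\xi=\Pi N_{\xi}, \qquad Lh=\sum_{C \in \Omega} h(C)\,z(C).
\]

\begin{claim}\label{claim:linear}
The map $M$ is injective. For every $u \in U$ we have $\kappa_u=\kappa$, and $Mu$ is a positive
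multiple of $\alpha_u$.
\end{claim}

\noindent {\bf Proof.}
By \eqref{eq:N} the function $N_u$ is $u$-odd and positive on $\Omega_u^{+}$. Hence $Mu$ is a
$u$-odd element of $V$. If $\kappa_u<\kappa$, then $Mu=0$. If $\kappa_u=\kappa$, then $Mu$ is a
multiple of $\alpha_u$, and it is a positive multiple because
$\langle Mu,\alpha_u\rangle=\langle N_u,\alpha_u\rangle>0$. In this case \eqref{eq:z} gives
\[
L\alpha_u=\Bigl(\sum_{C \in \Omega_u^{+}} \alpha_u(C)\,c_u(C)\Bigr)u,
\]
which is a positive multiple of $u$.

Thus every $u \in U$ is an eigenvector of $LM$. Its eigenvalue is positive if $\kappa_u=\kappa$
and zero otherwise. A linear map of $\R^d$ with $d+1$ eigenvectors in general position is scalar.
Since $\kappa_u=\kappa$ for at least one $u$, the scalar is positive. Therefore $M$ is injective
and $\kappa_u=\kappa$ for all $u \in U$.
\bbox

\medskip

Let $E=M(\R^d)$, a subspace of $V$ of dimension $d$. For $h \in E$ and $u \in U$, the function
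$h-h\circ\sigma_u$ is a $u$-odd element of $V$. By Claim \ref{claim:linear} it is a multiple of
$Mu$. Hence $\sigma_u$ preserves $E$, and acts on it as the orthogonal reflection that reverses
$Mu$. These reflections generate a finite group, because they are restrictions of permutations of
the coordinates of $\R^{\Omega}$. Identifying $E$ isometrically with $\R^d$, we see that $M$ takes
$U$ into the set of root directions of this group. This proves Theorem \ref{theorem:analytic}.
\bbox

\begin{corollary}\label{corollary:seven}
Two analytic convex bodies in $\R^3$ that have equal X-rays in seven directions in general
position coincide. The number seven cannot be replaced by six.
\end{corollary}

\noindent {\bf Proof.}
By Theorem \ref{theorem:analytic} it is enough to show that the largest number of root directions
in general position of a finite reflection group in $\R^3$ is six. We use the classification of
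these groups (see \cite[Chapter 2]{Hum90}), and the fact that a plane through the origin contains
at most two directions of a set in general position.

If the group is reducible, then its root directions lie in the union of a plane and a line, so at
most three are in general position. The tetrahedral group $A_3$ has only six root directions. The
root directions of the octahedral group $B_3$ are covered by the three coordinate planes, so at
most six are in general position.

The icosahedral group $H_3$ has fifteen root directions. Each of the six planes orthogonal to its
five-fold axes contains five of them, and each root direction lies in exactly two of these planes.
Hence at most $6 \cdot 2/2=6$ are in general position.

To see that six is attained, identify the root directions of $H_3$ with the edges of the complete
graph whose vertices are these six planes. Choose the edges of two disjoint triangles. Among any
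three chosen directions, two belong to the same triangle and so span one of the six planes. That
plane contains no other chosen direction. Therefore the three directions are linearly independent.
\bbox

\end{document}
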